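# The expected number of vertices of a random polytope increases in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_n$ be the expected number of vertices of the convex hull of $n$ independent uniform points in a convex body $K\subset\mathbb R^d$. In 2005 Vu asked whether $N_n$ is monotone in $n$. For general $K$ this was known only for $d\le 3$. We prove it for every convex body in every dimension. Moreover, $N_{n+1}-N_n\ge \gamma_d(\log n)^{d-2}/n$, and this order is optimal. The main ingredient is a sharp curvature inequality for the surface formed by the centroids of the caps of $K$ of a given volume.

## 1. Introduction

Let $K\subset\mathbb R^d$, $d\ge2$, be a convex body, that is, a compact convex set with nonempty interior. Let $P_n$ be the convex hull of $n$ independent uniform points in $K$, and let $N_n$ be its expected number of vertices. A new point can destroy many old vertices, so it is not clear that $N_{n+1}\ge N_n$. Vu [17, Section 8] asked whether this always holds; see also [9].

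### Previous results

- Devillers, Glisse, Goaoc, Moroz and Reitzner [9] proved strict monotonicity for $d=2$. For smooth bodies of positive curvature in any dimension, they showed that the expected number of *facets* is eventually increasing.
- For balls, Beermann and Reitzner [4] proved monotonicity of the expected number of facets. Bonnet et al. [5] extended this to beta distributions, and Kabluchko, Thäle and Zaporozhets [13] to all face numbers for these distributions.
- In December 2026, Aiger [1] settled the case $d=3$, with the bound $N_{n+1}-N_n>(n-1)/2^{n-2}$ for $n\ge 4$.

To our knowledge, the question was open for general convex bodies in every dimension $d\ge4$, even for large $n$. Bárány and Larman [3] proved that $N_n$ is at least of order $(\log n)^{d-1}$. They also showed that, for most convex bodies, its growth oscillates between nearly that order and nearly $n^{(d-1)/(d+1)}$.

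### New results

**Theorem 1.** *For each $d\ge2$ there is $\gamma_d>0$ such that, for every convex body $K\subset\mathbb R^d$ and every $n\ge d+1$,*
$$N_{n+1}-N_n\ \ge\ \gamma_d\,\frac{(\log n)^{d-2}}{n}.\tag{1}$$
*For $d\ge3$ we also have the explicit bound*
$$N_{n+1}-N_n\ \ge\ 2\Big(\frac d{d+1}\Big)^d\,\frac{d+1}{n+1}\ >\ \frac2e\cdot\frac{d+1}{n+1}.\tag{2}$$

Since $N_n=n$ for $n\le d+1$, the whole sequence is strictly increasing. This answers Vu's question.

If $K$ is a polytope, then $N_n=O((\log n)^{d-1})$ by [2]. Summing over $n$ shows that $\gamma_d$ in (1) cannot be replaced by any sequence tending to infinity.

For $d=3$, (1) replaces the exponentially small bound of [1] by the optimal order $(\log n)/n$. By Euler's relation the same improvement holds for edges and facets. We make no claim about faces of positive dimension when $d\ge4$.

Theorem 1 follows from a deterministic inequality. Write $|\cdot|$ for volume, and assume from now on that $|K|=1$. For $0<s<1$ put
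$$D_s=\Big\{\frac1s\int_K x\,\varphi(x)\,dx:\ 0\le\varphi\le1,\ \int_K\varphi=s\Big\},\qquad w(s)=|K\setminus D_s|.$$
The compact convex set $D_s$ is known as the Ulam floating body [12] or the zonoid trimmed region [14]. We will see that $w$ is $C^1$. Define
$$G(s)=w(s)-s\,w'(s).$$

**Theorem 2.**

(a) *$G(s)\ge0$ for all $s\in(0,1)$. If $d\ge3$, then $G(s)\ge 2\big(\frac d{d+1}\big)^d s$.*

(b) *There are $s_d\in(0,1)$ and $\gamma_d'>0$, depending only on $d$, such that $G(s)\ge\gamma_d'\,s\,(\log\frac1s)^{d-2}$ for $0<s\le s_d$.*

### Method

Our argument resembles in outline the strategy that Bonnet, Gusakova, Thäle and Zaporozhets [6] used for the mean distance of two random points. They write the expectation as an integral over directions, in terms of the volumes cut off by parallel hyperplanes. They then use Brunn's concavity principle to prove a sharp inequality in each direction.

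Section 2 gives the corresponding integral formula for $\mathbb E|P_n|$ and expresses $N_{n+1}-N_n$ as an average of $G$. For $d=3$, this volume formula and the reduction to the positivity of $G$ are due to Aiger [1, Propositions 4.2 and 4.3].

The main new step is the sharp inequality in each direction, Proposition 8. It comes from a form of Brunn's principle for pencils of hyperplanes. Section 4 integrates it over planar slices and proves Theorem 2(a). Section 5 proves Theorem 2(b).

**Notation.** $B$ is the Euclidean unit ball, $\sigma$ is $(d-1)$-dimensional Hausdorff measure, and $du$ denotes $\sigma$ on $S^{d-1}$. The symbols $\lesssim$ and $\gtrsim$ hide positive constants depending only on $d$.

## 2. Reduction to Theorem 2

For $u\in S^{d-1}$ and $s\in(0,1)$, let $t=t(u,s)$ be the number for which the cap
$$C=C(u,s)=K\cap\{\langle x,u\rangle\ge t\}$$
has volume $s$. We use the following notation, usually omitting $(u,s)$.

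- $y(x)=\langle x,u\rangle-t$ is the height above the base $Q=K\cap\{y=0\}$.
- $c$ is the centroid of $C$, and $\delta=y(c)>0$.
- $b$ is the centroid of $Q$, and $\Sigma=\int_Q(x-b)\otimes(x-b)\,d\sigma$. We regard $\Sigma$ as a positive definite operator on $u^\perp$.

The integral $\int_K\langle x,u\rangle\varphi\,dx$ is maximized over admissible $\varphi$ by $\varphi=\mathbf 1_C$. So the support function of $D_s$ is
$$h_s(u)=\langle c(u,s),u\rangle=\frac1s\int_0^s t(u,r)\,dr.\tag{3}$$

The next lemma is essentially Dupin's classical description of the surface of buoyancy; compare [12].

**Lemma 3.** *The body $D_s$ lies in $\operatorname{int}K$ and has $C^2$ boundary of positive curvature. Its boundary point with outer normal $u$ is $c(u,s)$, and its second fundamental form there is*
$$\mathrm{II}(\theta)=s\,\langle\Sigma^{-1}\theta,\theta\rangle,\qquad\theta\in u^\perp.$$
*The function $w$ is $C^1$ and increasing, $w(1^-)=1$, and*
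$$s\,w'(s)=\int_{\partial D_s}\delta\,d\sigma,\qquad \frac{d}{ds}\big(s^d|D_s|\big)=\int_{S^{d-1}}t\,\det\Sigma\;du.\tag{4}$$

*Proof.* Allow $u$ to be any nonzero vector. For a polynomial $p$, the integral of $p$ over $K\cap\{\langle x,u\rangle\ge t\}$ is a $C^1$ function of $(u,t)$ as long as the hyperplane meets $\operatorname{int}K$. Its differential is
$$(\dot u,\dot t)\mapsto\frac1{\|u\|}\int_{K\cap\{\langle x,u\rangle=t\}}p(x)\,(\langle x,\dot u\rangle-\dot t)\,d\sigma .$$
This follows by writing nearby hyperplanes as graphs over a fixed one and using dominated convergence.

Taking $p=1$, the implicit function theorem shows that $t(u,s)$ is $C^1$ and that $\nabla_ut=b$. Taking for $p$ the coordinate functions, we find that $c$ is $C^1$ and that, at a unit vector $u$,
$$s\,d_uc(\dot u)=\int_Qx\,\langle x-b,\dot u\rangle\,d\sigma=\Sigma\dot u\qquad(\dot u\in u^\perp).$$

The map $c(\cdot,s)$ is a continuous selection of the subdifferential of $h_s$, so it equals $\nabla h_s$. Hence $h_s$ is $C^2$, with Hessian $\Sigma/s$ on $u^\perp$. This gives the regularity of $\partial D_s$, the formula for $\mathrm{II}$, and the surface area measure $\det(\Sigma/s)\,du$; see [15, §2.5]. Centroids of caps lie in $\operatorname{int}K$, so $D_s\subset\operatorname{int}K$.

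By (3), $\partial_sh_s=-\delta/s$ and $\partial_s(sh_s)=t$, and both are jointly continuous in $(u,s)$. By Aleksandrov's variational formula [15, §7.5], the derivative of volume is the integral of the derivative of the support function against the surface area measure. Applying this to $D_s$ and to $sD_s$ gives (4). Finally, (3) shows that $D_s$ shrinks to the centroid of $K$ as $s\to1$. ∎

For $n\ge d+1$ let
$$\beta_n(s)=(d+1)\binom n{d+1}s^d(1-s)^{n-d-1}.$$
This is a probability density on $(0,1)$ with mean $(d+1)/(n+1)$.

**Proposition 4.** *For $n\ge d+1$,* $\displaystyle\ \mathbb E|P_n|=\int_0^1|D_s|\,\beta_n(s)\,ds.$

*Proof.* Almost surely $P_n$ is simplicial. Its volume is $\frac1d\sum_F t_F\,\sigma(F)$, where the facet $F$ has outer unit normal $u_F$ and lies in $\{\langle x,u_F\rangle=t_F\}$.

Condition on $d$ of the sample points, and suppose that they span the hyperplane of $Q(u,s)$. They form a facet with outer normal $u$ with probability $(1-s)^{n-d}$.

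Let $\Delta$ be the $(d-1)$-volume of the simplex on these $d$ points. By the affine Blaschke–Petkantschin formula [16, Theorem 7.2.7], Lebesgue measure on $d$-tuples, summed over the two orientations of their hyperplane, equals $(d-1)!\,\Delta\,d\sigma^{\otimes d}\,dt\,du$. Therefore
$$\mathbb E|P_n|=\binom nd\frac{(d-1)!}{d}\int_{S^{d-1}}\int_{\mathbb R} t\,(1-s)^{n-d}\int_{Q^d}\Delta^2\,d\sigma^{\otimes d}\,dt\,du,$$
where $s$ is the volume of the cap determined by $(u,t)$.

Now $(d-1)!\,\Delta$ is the absolute value of the determinant with columns $(1,x_i-b)\in\mathbb R\times u^\perp$. Expanding its square gives
$$\int_{Q^d}\Delta^2\,d\sigma^{\otimes d}=\frac{d!}{((d-1)!)^2}\,\sigma(Q)\det\Sigma .$$
Substitute $|ds|=\sigma(Q)\,|dt|$, use (4), and integrate by parts:
$$\mathbb E|P_n|=\binom nd\int_0^1(1-s)^{n-d}\,\frac d{ds}\big(s^d|D_s|\big)\,ds=(n-d)\binom nd\int_0^1s^d(1-s)^{n-d-1}|D_s|\,ds .$$
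Since $(n-d)\binom nd=(d+1)\binom n{d+1}$, this is the claim. ∎

**Corollary 5.** *For $n\ge d+1$,* $\displaystyle\ N_{n+1}-N_n=\int_0^1G(s)\,\beta_n(s)\,ds.$

*Proof.* A sample point is a vertex exactly when it lies outside the hull of the others. This gives Efron's identity [10], $N_{n+1}=(n+1)(1-\mathbb E|P_n|)$. Hence $N_{n+1}=(n+1)\int_0^1 w\beta_n$.

For $n\ge d+2$, differentiation gives $(s\beta_n)'=n(\beta_n-\beta_{n-1})$. Thus
$$N_{n+1}-N_n=\int_0^1w\,\big(\beta_n+(s\beta_n)'\big)\,ds=\int_0^1(w-sw')\,\beta_n\,ds.$$
The integration by parts is valid because $w$ is $C^1$, bounded and monotone, and $s\beta_n$ vanishes at $0$ and $1$.

For $n=d+1$ we have $(n+1)\beta_n=\beta_n+(s\beta_n)'$. The same integration by parts now has the boundary term $(d+1)w(1^-)=d+1=N_{d+1}$, which gives the claim. ∎

**Proof of Theorem 1 from Theorem 2.** Inequality (2) follows from Corollary 5, Theorem 2(a) and the value of the mean of $\beta_n$.

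For (1), consider the interval $[s_d/(2n),\,s_d/n]$. On it, $\beta_n\gtrsim n$, and $G\gtrsim(\log n)^{d-2}/n$ by Theorem 2(b). Outside it, $G\ge0$ by Theorem 2(a). Corollary 5 now gives (1). ∎

## 3. A sharp inequality for a single cap

We use the following case of the Borell–Brascamp–Lieb inequality [7, 8]. Let $\psi$ be positive and convex on an open convex set $\Omega\subset\mathbb R^m$, and let $\nu$ have density $\psi^{-(m+1)}$ on $\Omega$. If $A_0,A_1\subset\Omega$ are open sets of finite positive measure and $0<\lambda<1$, then
$$\frac1{\nu((1-\lambda)A_0+\lambda A_1)}\le\frac{1-\lambda}{\nu(A_0)}+\frac\lambda{\nu(A_1)}.\tag{5}$$

The next lemma is a concavity principle of Brunn–Busemann type for the pencil of hyperplanes $\{g=\tau f\}$.

**Lemma 6.** *Let $f,g$ be nonconstant affine functions that are nonnegative on a convex body $L\subset\mathbb R^d$. Then*
$$\int_L(g-f)_+\le\frac{(\int_Lg)^2}{\int_Lf+\int_Lg},\qquad\text{equivalently}\qquad\int_L\min(f,g)\ge\frac{\int_Lf\,\int_Lg}{\int_Lf+\int_Lg}.$$

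*Proof.* Put $F(\tau)=\int_L(g-\tau f)_+$ for $\tau\in\mathbb R$. We claim that $1/F$ is convex on the open interval $\{F>0\}$, which contains $0$.

After an affine change of coordinates we may assume that $f(x)=x_1$. The map
$$T(x)=(1/x_1,\,x_2/x_1,\dots,x_d/x_1)$$
is an involution of $\{x_1>0\}$ that takes segments to segments. In the variable $\xi=T(x)$ we have $dx=\xi_1^{-(d+1)}d\xi$, and $g(x)/x_1=\tilde g(\xi)$ for an affine function $\tilde g$. Hence
$$F(\tau)=\int_{T(\operatorname{int}L)}(\tilde g(\xi)-\tau)_+\,\xi_1^{-(d+2)}\,d\xi=\nu(A_\tau).$$
Here $\nu$ has density $\xi_1^{-(d+2)}$ on $\{(\xi,z)\in\mathbb R^{d+1}:\xi_1>0\}$, and
$$A_\tau=\{(\xi,z):\ \xi\in T(\operatorname{int}L),\ \tau<z<\tilde g(\xi)\}.$$
Since $T(\operatorname{int}L)$ is convex, $(1-\lambda)A_{\tau_0}+\lambda A_{\tau_1}\subset A_{(1-\lambda)\tau_0+\lambda\tau_1}$. So (5), with $m=d+1$, proves the claim.

As $g>0$ on $\operatorname{int}L$, we have $F(0)=\int_Lg$ and $F'(0)=-\int_Lf$. If $F(1)>0$, comparing $1/F$ with its tangent at $0$ gives
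$$\frac1{F(1)}\ge\frac1{\int_Lg}+\frac{\int_Lf}{(\int_Lg)^2}.$$
This is the first inequality, which is trivial if $F(1)=0$. The second follows from $\min(f,g)=g-(g-f)_+$. ∎

**Lemma 7.** *Let $y(x)=\langle x,u\rangle-t$ with $\|u\|=1$. Let $L\subset\{y\ge0\}$ be a convex body, and let $g$ be a nonconstant affine function that is nonnegative on $L$. Then*
$$\int_{L\cap\{y=0\}}g^2\,d\sigma\le\frac{2\,(\int_Lg)^2}{\int_Ly}.$$

*Proof.* We may assume that $L_0=L\cap\{y=0\}$ has dimension $d-1$. For $\tau>0$, Lemma 6 with $f=\tau y$ gives
$$\frac{(\int_Lg)^2}{\int_Ly}\ \ge\ \tau\int_L(g-\tau y)_+\ \ge\ \int_{L_0}\int_0^\infty\mathbf 1_L\big(x+\tfrac r\tau u\big)\,\Big(g\big(x+\tfrac r\tau u\big)-r\Big)_+\,dr\,d\sigma(x).$$
If $x$ is in the relative interior of $L_0$, then $x+\varepsilon u\in L$ for all small $\varepsilon>0$. By Fatou's lemma, the lower limit of the right side as $\tau\to\infty$ is at least $\frac12\int_{L_0}g^2\,d\sigma$. ∎

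**Proposition 8 (curvature inequality).** *Let $c=c(u,s)\in\partial D_s$, and let $\theta\in u^\perp$ be a unit vector. Write the tangent chord as*
$$K\cap(c+\mathbb R\theta)=[c-\rho_-\theta,\ c+\rho_+\theta].$$
*Then*
$$\rho_+\rho_-\,\mathrm{II}(\theta)\ \ge\ 2\delta .\tag{6}$$

*Proof.* **Step 1: split the cap into two parts whose centroids lie on the chord.** The function
$$a\mapsto\int_C|\langle a,x-c\rangle|\,dx$$
is a norm on $\mathbb R^d$, differentiable away from $0$. Let $a$ minimize it subject to $\langle a,\theta\rangle=1$. Put
$$\zeta(x)=\langle a,x-c\rangle,\qquad C_\pm=C\cap\{\pm\zeta\ge0\},\qquad s_\pm=|C_\pm|.$$
Both $C_\pm$ are convex bodies, and $s_++s_-=s$.

By the Lagrange condition, $\int_C\operatorname{sgn}(\zeta)\,(x-c)\,dx$ is parallel to $\theta$. Also $\int_C(x-c)\,dx=0$. Hence, for some $m\in\mathbb R$,
$$\int_{C_\pm}(x-c)\,dx=\pm m\theta .$$
Taking the inner product with $a$ gives $m=\int_{C_\pm}|\zeta|>0$. So the centroid of $C_\pm$ is $c\pm r_\pm\theta$, where $r_\pm=m/s_\pm$. Since $\theta\perp u$, it follows that $\int_{C_\pm}y=s_\pm\delta$.

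**Step 2: bound the curvature in terms of $r_\pm$.** Apply Lemma 7 to $L=C_\pm$ and $g=\pm\zeta$, and add the results:
$$\int_Q\zeta^2\,d\sigma\le\frac{2m^2}{\delta}\Big(\frac1{s_+}+\frac1{s_-}\Big)=\frac{2s\,r_+r_-}{\delta}.$$
Let $a'$ be the projection of $a$ onto $u^\perp$. Then $\langle a',\theta\rangle=1$ and
$$\langle\Sigma a',a'\rangle=\int_Q(\zeta-\zeta(b))^2\,d\sigma\le\int_Q\zeta^2\,d\sigma.$$
By Cauchy–Schwarz, $1\le\langle\Sigma a',a'\rangle\langle\Sigma^{-1}\theta,\theta\rangle$. Therefore
$$\mathrm{II}(\theta)\ge\frac{\delta}{2r_+r_-}.\tag{7}$$

**Step 3: compare $r_\pm$ with $\rho_\pm$.** Supporting hyperplanes of $K$ at the ends of the chord give affine functions $f_\pm$, nonnegative on $K$, with
$$f_\pm(c)=1,\qquad f_\pm(c\pm\rho_\pm\theta)=0.$$
The integral of $f_\pm/s_\pm$ over $C$ is $s/s_\pm$. So Lemma 6 gives
$$1=\frac{(s/s_+)(s/s_-)}{s/s_++s/s_-}\le\int_C\min\Big(\frac{f_+}{s_+},\frac{f_-}{s_-}\Big)\le\frac1{s_+}\int_{C_+}f_++\frac1{s_-}\int_{C_-}f_- .$$
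The right side equals
$$f_+(c+r_+\theta)+f_-(c-r_-\theta)=2-\frac{r_+}{\rho_+}-\frac{r_-}{\rho_-}.$$
Hence $r_+/\rho_++r_-/\rho_-\le1$, and the AM–GM inequality gives $4r_+r_-\le\rho_+\rho_-$. Together with (7), this proves (6). ∎

The constant $2$ is sharp in every dimension. Suppose that $C$ is a simplex and $\theta$ is an edge vector of $Q$ of length one. Then $\rho_\pm=1/(d+1)$ and $\mathrm{II}(\theta)=2(d+1)^2\delta$, so equality holds. The next section needs exactly this constant.

## 4. Proof of Theorem 2(a)

We first recall the classical tangent-sweep formula. Let $D$ be a planar convex body with $C^2$ boundary of curvature $\kappa>0$, contained in the interior of a planar convex body $L$. Let $p(\alpha)\in\partial D$ be the point with normal angle $\alpha$, and let $\theta(\alpha)$ be the positively oriented unit tangent there. Let $\rho_\pm(\alpha)$ be the distance from $p(\alpha)$ to $\partial L$ in the direction $\pm\theta(\alpha)$.

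For each sign, the map $(\alpha,r)\mapsto p(\alpha)\pm r\theta(\alpha)$, $r>0$, is a bijection onto $\mathbb R^2\setminus D$ with Jacobian of absolute value $r$. So $\operatorname{area}(L\setminus D)=\frac12\int_0^{2\pi}\rho_\pm^2\,d\alpha$ for each sign. Averaging the two formulas,
$$\operatorname{area}(L\setminus D)=\frac14\int_0^{2\pi}(\rho_+^2+\rho_-^2)\,d\alpha\ \ge\ \frac12\int_{\partial D}\rho_+\rho_-\,\kappa\,dl,\tag{8}$$
where $dl$ is arc length.

For $d=2$, formulas (8), (6) and (4) give $w(s)\ge\int_{\partial D_s}\delta\,dl=sw'(s)$, as required.

Now let $d\ge3$. Fix a two-dimensional linear subspace $E$. Let $\pi$ be the orthogonal projection onto $E^\perp$, and let $u_E$ denote the projection of $u$ onto $E$.

For $z$ in the interior of $\pi D_s$ relative to $E^\perp$, the plane $z+E$ meets $\operatorname{int}D_s$. It therefore cuts $\partial D_s$ transversally, in a $C^2$ curve $\Gamma_z$. Consider a point of $\Gamma_z$ with unit tangent $\theta$, where $D_s$ has outer normal $u$. By Meusnier's theorem, the curvature of $\Gamma_z$ there is $\kappa=\mathrm{II}(\theta)/\|u_E\|$. So (8) and (6) give
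$$\operatorname{area}\big((K\setminus D_s)\cap(z+E)\big)\ \ge\ \int_{\Gamma_z}\frac{\delta}{\|u_E\|}\,dl.\tag{9}$$

The curves $\Gamma_z$ cover all of $\partial D_s$ except the points with normal in $E^\perp$. These points form a $\sigma$-null set, because they are the image of a lower-dimensional sphere under the $C^1$ map $c(\cdot,s)$. The coarea factor of $\pi:u^\perp\to E^\perp$ is $(1-\|\pi u\|^2)^{1/2}=\|u_E\|$. Integrating (9) over $z$ and using the coarea formula and (4), we obtain
$$\big|\{x\in K\setminus D_s:\ \pi x\in\pi D_s\}\big|\ \ge\ \int_{\partial D_s}\delta\,d\sigma=sw'(s).$$
Consequently,
$$G(s)\ \ge\ \big|\{x\in K:\ \pi x\notin\pi D_s\}\big|.\tag{10}$$

Choose a unit vector $e\in E^\perp$. The two sets $K\cap\{\langle x,\pm e\rangle>h_s(\pm e)\}$ are disjoint, and both lie in the set on the right of (10). Each is the part of a cap $C(\pm e,s)$ on one side of a hyperplane through the centroid of that cap. By Grünbaum's inequality [11], such a part contains at least the fraction $(d/(d+1))^d$ of the volume of the cap. Hence $G(s)\ge2(d/(d+1))^ds$. ∎

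This already proves (2), and with it monotonicity in every dimension.

## 5. Proof of Theorem 2(b)

We bound $G(s)$ from below, up to an error $O(s^2)$, by the probability that a random line misses $D_s$.

### Preliminaries

We use Minkowski's classical inclusion $c-\frac1d(C-c)\subset C$, valid for any convex body $C$ with centroid $c$. It implies that
$$f\le(d+1)f(c)\ \text{ on }C\quad\text{for every affine }f\text{ that is nonnegative on }C.\tag{11}$$

For $x\in K$ let $M(x)=K\cap(2x-K)$ be the Macbeath region, which is symmetric about $x$. Then
$$|M(x)|\ge s\ \Longrightarrow\ x\in D_s\ \Longrightarrow\ |M(x)|\ge d^{-d}s.\tag{12}$$
For the first implication, take $\varphi=s\mathbf 1_{M(x)}/|M(x)|$ in the definition of $D_s$. For the second, Minkowski's inclusion gives $M(c)\supset c+\frac1d(C-c)$ at each $c=c(u,s)\in\partial D_s$. The bound extends to all of $D_s$ because $|M(\cdot)|^{1/d}$ is concave on $K$, by the Brunn–Minkowski inequality.

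The function $w$ is invariant under volume-preserving affine maps of $K$. By John's theorem we may assume that
$$r_0B\subset K\subset r_0^{-1}B,\qquad r_0=r_0(d)>0.$$
Assume from now on that $s\le|\frac{r_0}2B|$. Then $\frac{r_0}2B\subset D_s$ by (12).

At a point $c=c(u,s)\in\partial D_s$ define three positive numbers:

- $h=\langle c,u\rangle$, which lies in $[r_0/2,\,1/r_0]$;
- $\eta$, determined by $(1+\eta)c\in\partial K$;
- $\ell$, the largest radius such that $c+(\ell B\cap u^\perp)\subset K$.

By (11), $y\le(d+1)\delta$ on $C$, and hence on $K$. Evaluating at $(1+\eta)c$ gives $\eta h\le d\delta$. In particular $\eta\lesssim\delta\lesssim1$.

As in [1], we use radial coordinates on $K\setminus D_s$:
$$x=\lambda c,\qquad c\in\partial D_s,\quad 1<\lambda\le1+\eta,\qquad dx=\lambda^{d-1}h\,d\lambda\,d\sigma(c).\tag{13}$$
Put
$$I(s)=\int_{\partial D_s}\frac{\eta\,\delta}{\ell}\,d\sigma .$$

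**Lemma 9.** *There are $k_1,k_2>0$, depending only on $d$, such that $G(s)\ge k_1I(s)-k_2s^2$.*

*Proof.* By (13) and (4),
$$G(s)\ge\int_{\partial D_s}(\eta h-\delta)\,d\sigma.\tag{14}$$

Fix $c\in\partial D_s$. Choose an affine function $f$, nonnegative on $K$, with $f(c)=1$ and $f((1+\eta)c)=0$. Then $f(0)=1+1/\eta$. We have $t=h-\delta$ and
$$\operatorname{div}\big(f(x)y(x)\,x\big)=(d+2)fy-f(0)\,y+tf .$$
Let $\mathbf n$ be the outer unit normal of $C$. The divergence theorem gives
$$J:=\int_{\partial C}fy\,\langle x,\mathbf n\rangle\,d\sigma=(d+2)\int_Cfy+s\Big(h-2\delta-\frac\delta\eta\Big).\tag{15}$$
We also have
$$2^{-d-2}s\delta\le\int_Cfy\le(d+1)s\delta.\tag{16}$$
The upper bound follows from (11). The lower bound holds because $f\ge\frac12$ and $y\ge\frac\delta2$ on $\frac12(c+C)$.

Next we bound $J$ from below. Choose a unit vector $\theta\perp u$ with $c+\ell\theta\in\partial K$. Choose an affine function $g$, nonnegative on $K$, with $g(c)=1$ and $g(c+\ell\theta)=0$. By (11), $0\le g\le d+1$ on $C$. So every chord of $C$ parallel to $\theta$ has length at most $(d+1)\ell$.

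On each such chord $y$ is constant and $f$ is affine, so $fy$ is largest at an endpoint. Integrate over these chords. Since orthogonal projection does not increase $\sigma$,
$$\int_Cfy\le(d+1)\,\ell\int_{\partial C}fy\,d\sigma .$$
On $\partial C\cap\{y>0\}$ the vector $\mathbf n$ is an outer normal of $K$, so $\langle x,\mathbf n\rangle\ge r_0$ there. With (16) this gives $J\gtrsim s\delta/\ell$. Now (15) and (16) yield
$$\eta h-\delta\ \ge\ \eta\delta\Big(\frac{2k_1}{\ell}-k_3\Big)\tag{17}$$
for some $k_1,k_3>0$ depending only on $d$.

If $\ell\le k_1/k_3$, the right side of (17) is at least $k_1\eta\delta/\ell$. If $\ell>k_1/k_3$, note that $C$ contains a cone of height $\delta$ over the disc $c+(\ell B\cap u^\perp)$. Then $\delta\lesssim s$, and so $\eta\delta\lesssim s^2$. In both cases
$$\eta h-\delta\ge k_1\frac{\eta\delta}\ell-k_4s^2,$$
with $k_4$ depending only on $d$. Insert this in (14) and use $\sigma(\partial D_s)\le\sigma(r_0^{-1}S^{d-1})$. ∎

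Let $X$ be uniform in $K$ and let $\Theta$ be uniform on $S^{d-1}$, independent of $X$. Put
$$\mu(s)=\mathbb P\big((X+\mathbb R\Theta)\cap D_s=\emptyset\big).$$

**Lemma 10.** $\mu(s)\lesssim I(s)$.

*Proof.* The Jacobian in (13) is $\lesssim1$. So it suffices to prove that, for $x=\lambda c$ with $1<\lambda\le1+\eta$,
$$\mathbb P\big((x+\mathbb R\Theta)\cap D_s=\emptyset\big)\lesssim\delta/\ell .\tag{18}$$
Put $\tau=4^{d-1}d^{d+1}\delta/r_0$. If $\tau>\frac12$, then $\delta/\ell\gtrsim1$ and (18) is trivial. So assume $\tau\le\frac12$.

The origin-symmetric body $A=M(c)-c$ contains $\ell B\cap u^\perp$, and $|A|\ge d^{-d}s$ by (12). Since $y\le(d+1)\delta$ on $K$, the width of $A$ in direction $u$ is at most $2d\delta$. Its projection onto $u^\perp$ therefore has measure at least $s/(2d^{d+1}\delta)$. It follows that
$$\big|\tfrac14A+\tau r_0B\big|\ \ge\ 2\tau r_0\cdot4^{1-d}\cdot\frac{s}{2d^{d+1}\delta}=s .$$

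Let $p=(1-\tau)c$ and $v\in\frac\ell4B\cap u^\perp$, so that $v\in\frac14A$. By convexity,
$$K\supset(1-\tau)(c+A)+\tau r_0B\supset p+v+\big(\tfrac14A+\tau r_0B\big).$$
The last set is symmetric about $p+v$, so $|M(p+v)|\ge s$. By (12), $D_s$ contains the disc $p+(\frac\ell4B\cap u^\perp)$.

We have $\|x-p\|\le(\eta+\tau)\|c\|\lesssim\delta$. The line $x+\mathbb R\Theta$ meets the hyperplane $p+u^\perp$ within distance $2\|x-p\|/|\langle\Theta,u\rangle|$ of $p$. So it can miss the disc only if $|\langle\Theta,u\rangle|\lesssim\delta/\ell$. This event has probability $\lesssim\delta/\ell$, which proves (18). ∎

The last lemma adapts the slicing argument of Bárány and Larman [3] from points to lines.

**Lemma 11.** $\mu(s)\gtrsim s\,(\log\frac1s)^{d-2}$.

*Proof.* Condition on $\Theta$, and choose orthonormal coordinates with $\Theta=e_d$. For $x\in\operatorname{int}K$ and $0\le j\le d-1$, let
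$$K_j=\{x'\in K:\ x'_i=x_i\text{ for }i\le j\},$$
and put
$$V_j=\operatorname{vol}_{d-j}(K_j),\qquad q_j=\frac{\operatorname{vol}_{d-j}\big(K_j\cap(2x-K_j)\big)}{V_j}.$$
Thus $q_0=|M(x)|$ and $q_{d-1}\le1$.

For $1\le j\le d-1$, let $U_j(x)$ be the fraction of the volume of $K_{j-1}$ that lies in $\{x'_j\le x_j\}$. These are successive conditional distribution functions. So $U_1(X),\dots,U_{d-1}(X)$ are independent and uniform on $(0,1)$. None of them depends on the last coordinate.

Fix $j$ and let $r=x_j-\min_{x'\in K_{j-1}}x'_j$. The body $K_{j-1}\cap(2x-K_{j-1})$ is symmetric about $x$ and has width at most $2r$ in direction $e_j$. By Brunn's principle, its largest section orthogonal to $e_j$ is the central one. Hence
$$q_{j-1}V_{j-1}\le2r\,q_jV_j .$$
The set $K_{j-1}\cap\{x'_j\le x_j\}$ contains a cone of height $r$ over $K_j$, so $rV_j\le d\,U_jV_{j-1}$. Thus $q_{j-1}\le2d\,U_j\,q_j$. Multiplying over $j$ gives
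$$|M(x)|\le(2d)^{d-1}\,U_1(x)\cdots U_{d-1}(x).$$

The right side is constant along $(x+\mathbb Re_d)\cap\operatorname{int}K$. By (12), this line misses $D_s$ whenever
$$U_1\cdots U_{d-1}<\varepsilon:=d^{-d}(2d)^{1-d}s.$$
The variable $-\log(U_1\cdots U_{d-1})$ is a sum of $d-1$ independent standard exponentials. So this event has probability
$$\varepsilon\sum_{i=0}^{d-2}\frac{(\log(1/\varepsilon))^i}{i!}\ \gtrsim\ s\,\Big(\log\frac1s\Big)^{d-2}.\qquad∎$$

Lemmas 9–11 give
$$G(s)\ge k\,s\,\Big(\log\frac1s\Big)^{d-2}-k_2s^2,$$
where $k>0$ depends only on $d$. For $s$ below a threshold depending only on $d$, the second term is at most half of the first. This proves Theorem 2(b) and completes the proof of Theorem 1. ∎
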